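\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\U}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\bQ}{\boldsymbol Q}
\DeclareMathOperator{\ext}{ext}

\begin{document}

\title{Scalar perturbation theory in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $L$-loop coefficient of the primitive $\phi^4$ beta function can be computed to relative accuracy $\varepsilon$ by a randomized algorithm in time polynomial in $L$ and $1/\varepsilon$. The same holds, at fixed multiplicity, for the sum of all convergent 1PI graphs of any massive super-renormalizable $\phi^k$ theory in integer dimension. This includes the complete 1PI correlation functions of $\phi^3$ theory in three dimensions. The result answers a question of Borinsky, whose global tropical sampling has only exponential or weaker guarantees at fixed accuracy. The main step is to show that all moments of the Feynman integral of a random graph agree, up to a power of $L$, with powers of the instanton prediction. We also show that a polynomial dependence on the multiplicity is impossible for general Euclidean momenta unless $\mathrm{NP}=\mathrm{RP}$.
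\end{abstract}

\section{Introduction}
\subsection{Physical motivation}

A perturbative coefficient is a single number, but it is defined as a sum of factorially many high-dimensional integrals. It is natural to ask whether this expense belongs to the number or only to its definition.

Borinsky \cite{Bor25} gave strong evidence for the second alternative. He solved a tropical deformation of scalar field theory and used the solution to sample $L$-loop metric graphs in polynomial time. The samples follow the tropical measure, however, and must be reweighted to the physical one. The resulting bound on the number of samples is exponential in $L$ for the primitive $\phi^4$ beta function and super-exponential for $\phi^3$ theory in three dimensions. He asked for a method whose total cost is provably polynomial in the loop order, the multiplicity and the accuracy \cite[\S\S 5.4, 6]{Bor25}.

\subsection{Overview of the results}

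We answer this question in integer dimensions: positively for the loop order and the accuracy, and negatively for the multiplicity.

Our main result (Theorem~\ref{thm:main}) is an algorithm that computes the $L$-loop $n$-point coefficient within a factor $1\pm\varepsilon$. For fixed $n$, its runtime is \emph{polynomial in $L$, in $1/\varepsilon$ and in the size of the Euclidean momenta}. It also samples from the \emph{undeformed} Feynman measure on the moduli space of graphs, up to an error $\varepsilon$. It applies to the convergent graphs of every massive super-renormalizable $\phi^k$ theory, and to the primitive vertex graphs of $\phi^3$, $\phi^4$ and $\phi^6$ theory in their critical dimensions. Both applications of \cite{Bor25} are included.

The algorithm draws graphs uniformly and integrates each one in polynomial time (Proposition~\ref{prop:single}). The difficulty is to prove that few graphs suffice. Let $I_G$ be the Feynman integral of a random graph with $E$ edges, and let $\Lambda$ be the sharp Sobolev constant of the theory. We show (Theorem~\ref{thm:moments} and Lemma~\ref{lem:first}) that, for every fixed $q\geq1$,
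\[
\EE\big[I_G^{\,q}\big]=\Lambda^{qE}\,L^{O(1)}.
\]

Finally, if $n$ is part of the input, then it is NP-hard to approximate even the one-loop coefficient of $\phi^3$ theory within a factor $2^n$, for momenta of polynomial size (Theorem~\ref{thm:hard}).

The degrees of our polynomials are very large, so these are statements about complexity and not practical runtime estimates. We do not treat non-integer dimensions or the subtraction of subdivergences.

\subsection{Relation to previous works}

Tropical integration of a single graph \cite{Bor20}, which builds on Panzer's Hepp bound \cite{Pan}, takes exponential time. Global samplers were introduced by Salvatori \cite{Sal} and Borinsky \cite{Bor25}. The closest later work is that of Moult and Wang \cite{MW}. They combine the global tropical sampler with annealing, reach 325 loops in three-dimensional $\phi^3$ theory, and report a cost that grows as a power of $L$. That scaling is a numerical finding. We know of no earlier proof of a polynomial bound.

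Balduf \cite{Bal} computed over a million $\phi^4$ periods and found heavy tails, with normalized moments that appear to diverge. For this reason uniform sampling of graphs was considered unpromising in \cite{Bor25}. We show that any such divergence is at most polynomial.

The role of the instanton at large order goes back to Lipatov \cite{Lip}. Rigorous versions for $\phi^4$ theory are due to Breen \cite{Bre} in two dimensions and to Magnen and Rivasseau \cite{MR} in three, with an upper bound in four dimensions in \cite{MNRS}. These results control sums of graphs up to factors $\ee^{o(L)}$. We need polynomial precision, and we need it for sums of squares.

We borrow several ideas. The lower bound rests on Ruozzi's inequality for graph covers \cite{Ruo} and on Vontobel's averaging over covers \cite{Von}. Our power counting is a variant of \cite{FMRS}, proved with a H\"older inequality in the style of Finner \cite{Fin}. The separation of heavy boxes imitates concentration-compactness \cite{Lio}. Polynomial-time integration of log-concave functions is due to Applegate and Kannan \cite{AK}. The hardness proof adapts the reduction from three-dimensional matching to 4-partition in \cite{GJ}.

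\subsection{Plan of the paper}

Section~\ref{sec:pre} fixes notation and collects basic estimates. Section~\ref{sec:dist} proves the moment bounds. Section~\ref{sec:algo} contains the algorithm and the hardness result. We specialize to two examples in Section~\ref{sec:app} and list open problems in Section~\ref{sec:persp}.

\subsection{A brief overview of the moment bound}

In position space, $I_G^q$ is the Feynman integral of the same graph on $(\R^D)^q$, with the product propagator. The Sobolev constant of this replicated theory is $\Lambda^q$. So it suffices to prove a Lipatov bound with polynomial loss in a form that survives replication.

We divide positions and scales into boxes. Only boundedly many boxes can hold a fixed fraction of the edges. Near these we split off a kernel of finite rank from the propagator, and we count its contractions exactly. The remaining edges form clusters whose sum converges. Clusters with loops contribute a bounded factor, and the Sobolev inequality bounds the sum over trees. A separate argument shows that polynomially many boxes are enough.

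\section{Preliminaries}\label{sec:pre}
\subsection{Perturbation theory}

Fix integers $k\geq3$, $D\geq1$ and $n\geq1$. We treat two cases together:
\begin{itemize}
\item[(M)] the \emph{massive} case, where $(k-2)D<2k$ and $m=1$;
\item[(C)] the \emph{critical} case, where $(k-2)D=2k$, $m=0$ and $n=k$.
\end{itemize}
Positive constants $c,C$ may change from line to line. Unless stated otherwise, they depend only on $k,D,n$ and the order $q$ of the moment.

A \emph{diagram} has vertices $1,\dots,N$, each with $k$ numbered half-edges. Of these, $n$ are labelled legs and the others are paired into $E=(kN-n)/2$ edges. There are $\mathsf D_{N,n}=(kN)!/(2^EE!)$ diagrams, and $\EE$ is the uniform average over them. A connected diagram has $L=E-N+1$ loops, so $L$, $N$ and $E$ determine each other linearly.

For a set $B$ of edges with loop number $L(B)$, put $\omega(B)=|B|-DL(B)/2$. This is additive over components. If $B$ is connected with $a$ vertices, then
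\begin{equation}\label{eq:omega}
2\omega(B)=D(a-1)-(D-2)|B|,\qquad\text{which equals }\tfrac Dk\big(\ext(B)-k\big)\text{ in case (C)},
\end{equation}
where $\ext(B)=ka-2|B|$. A diagram is \emph{convergent} if $\omega(B)>0$ for all $B\neq\emptyset$. In case (M), it is \emph{admissible} if it is convergent and 1PI, that is, connected and bridgeless. In case (C), it is admissible if it is \emph{primitive}: connected, with $\omega(B)>0$ for all $\emptyset\neq B\subsetneq E_G$.

Let $\U_G(x)=\sum_T\prod_{e\notin T}x_e$, summed over spanning trees. For external momenta $p_i\in\R^D$ with sum zero, let $\mathcal R_G(x)\geq0$ be the minimum of $\sum_ex_e|l_e|^2$ over all routings $(l_e)$ of these momenta through $G$. We write $P=\sum_i|p_i|$, and set $P=\mathcal R_G=0$ in case (C). The Feynman integral of an admissible diagram is
\begin{equation}\label{eq:I}
I_G(p)=\int \U_G(x)^{-D/2}\exp\Big(-m^2\sum_ex_e-\mathcal R_G(x)\Big)\,\dd x .
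\end{equation}
The domain is $\R_{>0}^E$ in case (M). In case (C) it is the slice $x_{e_0}=1$ for any one edge $e_0$, and \eqref{eq:I} is the period of $G$. We put $I_G(p)=0$ for inadmissible diagrams and $I_G=I_G(0)$. We want to compute, for $L\geq1$, the sum over isomorphism classes
\begin{equation}\label{eq:Gamma}
\Gamma_{L,n}(p)=\sum_{[G]}\frac{I_G(p)}{|\mathrm{Aut}(G)|}=\frac{\mathsf D_{N,n}}{N!\,k!^N}\;\EE[I_G(p)] .
\end{equation}

If $k=3$, $D\leq3$ and $n\geq2$, or if $D=1$, then all 1PI graphs are convergent and \eqref{eq:Gamma} is the coefficient $\widetilde\Gamma^1_{L,n}$ of \cite{Bor25}. These are all the integer pairs $(k,D)$ that satisfy the convergence hypothesis made there. For $D=2$, only self-loops are excluded, and we obtain the normal-ordered theory. For $k=D=4$ we have $\beta^{\mathrm{prim}}_{L+1}=2\Gamma_{L,4}$.

We record two consequences of \eqref{eq:omega} in case (M). First, \emph{a diagram without cycles of length at most $2D$ is convergent}. Indeed, its connected subgraphs with $a\leq2D$ are trees, and for $D\geq2$ the bound $|B|\leq ka/2$ gives $2\omega(B)\geq a/2-D$. Second, let $\vartheta$ be the infimum of $1/k$ and the ratios $(a-1)/(2|B|)$ over connected $B$ with $\omega(B)>0$. Each ratio exceeds $(D-2)/(2D)$, and it is at least $(a-1)/(ka)$, which tends to $1/k>(D-2)/(2D)$. Hence
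\begin{equation}\label{eq:theta}
\vartheta>\frac{D-2}{2D},\qquad\text{and}\qquad\omega(B)\geq c|B|\ \text{ in every convergent diagram.}
\end{equation}

\subsection{Position space and the instanton}

Let $g_x(y)=x^{-D/2}\ee^{-\pi|y|^2/x}$, and let $K(y)=\int_0^\infty\ee^{-m^2x}g_x(y)\,\dd x$ be the propagator. For a connected diagram, the matrix-tree theorem gives
\begin{equation}\label{eq:pos}
\U_G(x)^{-D/2}=\int\prod_{e=uv}g_{x_e}(y_u-y_v)\prod_{v\neq v_0}\dd y_v ,
\end{equation}
where the position of one vertex $v_0$ is fixed arbitrarily. The Sobolev constant
\[
\Lambda=\sup_f\ \|f\|_k^2\Big/\int\Big(\frac{|\nabla f|^2}{4\pi}+m^2f^2\Big)
\]
is finite. With $k'=k/(k-1)$, it satisfies
\begin{equation}\label{eq:HLS}
(f,K^{\otimes q}f')\leq\Lambda^q\,\|f\|_{k'}\|f'\|_{k'}\qquad\text{for }f,f'\geq0\text{ on }(\R^D)^q .
\end{equation}
For $q=1$ this is duality. For larger $q$, apply that case to one factor at a time.

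The supremum is attained by a positive, continuous, radial function $\psi$ \cite{Tal,BL}. In case (C) it is a multiple of $(1+|y|^2)^{-(D-2)/2}$. In case (M) it decays at the same rate as $K$, namely $|y|^{-(D-1)/2}\ee^{-2\sqrt\pi|y|}$ \cite{GNN}; for $D=1$ it is a power of a hyperbolic secant. Normalizing $\|\psi\|_k=1$, we thus have
\begin{equation}\label{eq:psi}
K\psi^{k-1}=\Lambda\psi,\qquad \psi\leq C,\qquad \psi(y)\leq CK(y-y')\ \text{ for }|y'|\leq1 .
\end{equation}

\subsection{Random diagrams}

The following lemma uses the expansion argument of Bollob\'as \cite{Bol88}.

\begin{lemma}\label{lem:random}
Fix $g$. For large $N$, with probability bounded away from zero, a random diagram is admissible, has no cycle of length at most $g$, and has no two legs within distance $g$.
\end{lemma}
\begin{proof}
For a set $A$ of $a\leq N/2$ vertices, let $\ext(A)$ count the half-edges at $A$ that are not paired inside $A$. A given set of $2r$ half-edges is paired within itself with probability $\binom Er/\binom{kN}{2r}\leq\binom{kN}{2r}^{-1/2}$. For $j\leq\eta a$, log-concavity gives $\binom{kN}{ka-j}\geq\binom Na^{k-1}\binom N{a-j}\geq\binom Na^{k-\eta}$. For a small constant $\eta$, the expected number of $a$-sets with $\ext(A)\leq\eta a$ is therefore at most
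\[
\sum_{j\leq\eta a}\binom{ka}j\binom Na^{-(1-\eta)/2}\leq2^{a/10}\binom Na^{-(1-\eta)/2}\leq\binom Na^{-1/3}.
\]
The sum over $1\leq a\leq N/2$ tends to zero.

We may assume $g\geq\max\{2D,(k+n)/\eta\}$. The numbers of cycles of lengths $1,\dots,g$ converge to independent Poisson variables \cite{Bol80}, and two legs lie within distance $g$ with probability $O(1/N)$. So with probability bounded away from zero, none of these three kinds of defect occurs. Then each non-empty $A$ with $|A|\leq N/2$ either has $\ext(A)>k+n$ or induces a forest with at most one leg in each component. In both cases at least two edges leave $A$, so the diagram is 1PI. This settles case (M).

In case (C), the same alternative shows that more edges leave $A$ than there are legs at $A$. Hence the complement of $A$ has $\ext>k$. So does $A$ itself if $|A|\geq2$, and so does every proper spanning subgraph. By \eqref{eq:omega}, the diagram is primitive.
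\end{proof}

\subsection{Logarithmic Schwinger parameters}

Substituting $x_e=\ee^{t_e}$ gives $I_G=\int\ee^{-H(t)}\dd t$, with $t_{e_0}=0$ in case (C), where
\[
H(t)=\frac D2\log\U_G(\ee^{t})-\sum_et_e+m^2\sum_e\ee^{t_e}.
\]
The logarithm of a sum of exponentials is convex, so $H$ is convex. Put $B_s=\{e:t_e\leq s\}$ and $t_e^-=\max\{-t_e,0\}$. Kruskal's spanning tree $T$ has $|B_s\setminus T|=L(B_s)$ for all $s$. We bound $\U_G$ from below by the monomial of $T$, after replacing each $x_e$ by $\min\{x_e,1\}$ in case (M). This gives
\begin{equation}\label{eq:coercive}
H\geq\int_{\R}\omega(B_s)\,\dd s\ \text{ in case (C)},\qquad
H\geq\int_{-\infty}^0\omega(B_s)\,\dd s+\frac12\sum_e\ee^{t_e}\ \text{ in case (M)}.
\end{equation}
Since $\omega$ takes values in $\frac12\Z$, every admissible diagram has $H(t)\geq\frac12\|t\|_\infty$.

\section{The distribution of Feynman integrals}\label{sec:dist}

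\begin{theorem}\label{thm:moments}
Let $N\geq2$.
\begin{enumerate}
\item[(i)] Every admissible diagram without self-loops has $I_G\geq c\,\Lambda^E$.
\item[(ii)] For every integer $q\geq1$ there is a constant $C$ with $\EE[I_G^{\,q}]\leq N^C\Lambda^{qE}$.
\end{enumerate}
\end{theorem}

\subsection{A lower bound for every graph}

\begin{lemma}\label{lem:bethe}
Let $S$ be a diagram without self-loops, with any number of legs. Put $K$ on its edges and $\psi$ on its legs, and integrate over the positions of all vertices. The result is at least $\Lambda^{|E_S|}$.
\end{lemma}
\begin{proof}
Write $y_v=r_vo_v$ with unit vectors $o_v$, and fix distinct radii $r_v$. Replace $K(y_u-y_v)$ by $K(y_u-O_ey_v)$, with an orthogonal matrix $O_e$ for each edge. This factor is a power series in $o_u\cdot O_eo_v$ with non-negative coefficients. The even moments of the uniform measure on the sphere are positive multiples of sums over pairings. So the angular integral is a non-negative combination of products of traces of orthogonal matrices, and it is largest when all $O_e=1$. We may therefore average each $O_e$ over the orthogonal group.

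By the mean value property, the averaged propagator is $\bar K(r,r')=\phi_0(\min\{r,r'\})K(\max\{r,r'\})$. Here $\phi_0$ is the radial solution of $\nabla^2\phi_0=4\pi m^2\phi_0$ with $\phi_0(0)=1$. Since $\phi_0/K$ increases, the kernel $\kappa(r,r')=\bar K(r,r')/(\Lambda\psi(r)\psi(r'))$ is log-supermodular. Let $\rho$ be the law of $|y|$ under $\psi^k\dd y$. Then $\iint\kappa\,\dd\rho\,\dd\rho=1$ by \eqref{eq:psi}, and it remains to show
\begin{equation}\label{eq:sid}
Z(S):=\int\prod_{e=uv}\kappa(r_u,r_v)\prod_v\dd\rho(r_v)\geq\Big(\iint\kappa\,\dd\rho\,\dd\rho\Big)^{|E_S|}.
\end{equation}
It suffices to prove \eqref{eq:sid} for finitely supported probability measures $\rho$. Weak limits then give it for $\rho$ conditioned on a compact interval, and monotone convergence removes the conditioning. We may also discard isolated vertices.

Ruozzi \cite[Theorem~4.1]{Ruo} proved that, for a product of log-supermodular factors in binary variables, the partition function of any $j$-fold cover is at most the $j$-th power of the original one. This applies to variables in a finite chain: encode them by monotone bit strings and extend the factors by zero. Thus $Z(S)^j$ is at least the average of $Z$ over the covers defined by independent random permutations on the edges.

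Let $z=\iint\kappa\,\dd\rho\,\dd\rho$ and $\pi=z^{-1}\kappa\,\rho\otimes\rho$, with marginal $\nu$. Keep the configurations whose empirical law is $\nu$ over each vertex and $\pi$ over each edge, up to rounding. As $j\to\infty$, Stirling's formula gives, in terms of the relative entropy $\mathrm{KL}$,
\begin{align*}
\log Z(S)&\geq|E_S|\Big(\int\log\kappa\,\dd\pi-\mathrm{KL}(\pi\,|\,\nu\otimes\nu)\Big)-|V_S|\,\mathrm{KL}(\nu\,|\,\rho)\\
&=|E_S|\log z+(2|E_S|-|V_S|)\,\mathrm{KL}(\nu\,|\,\rho)\ \geq\ |E_S|\log z.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}(i)]
In case (M), use \eqref{eq:pos} with $y_{v_0}=0$. The edges at $v_0$ and the remaining legs are the legs of $G-v_0$. They carry the functions $K$ and $1$, which are at least $c\psi$. Apply Lemma~\ref{lem:bethe}.

In case (C), choose $v_0$ adjacent to a vertex $v_1$ that has a leg, and let $F=\psi^2/K$. By scale invariance, the position-space integral with $y_{v_0}=0$ and an extra factor $F(y_{v_1})$ equals $2I_G\int_0^\infty F(r)\,\dd r/r$, and the last integral is finite. The factor $F$ turns the edge $v_0v_1$ and the leg at $v_1$ into two copies of $\psi$. Conclude as before.
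\end{proof}

\subsection{Power counting}

A \emph{box} is a pair $Q=(j,\xi)$ of a scale $j\in\Z$ and a point $\xi\in2^{-j}\Z^D$. It stands for the set of $(x,\zeta)$ with $4^{-j}\leq x<4^{1-j}$ and $\zeta\in\xi+[0,2^{-j})^D$. Giving each edge a midpoint $\zeta$, we get $K=\sum_QK_Q$, where
\[
K_Q(y,y')=\int_Q\ee^{-m^2x}g_{x/2}(y-\zeta)\,g_{x/2}(y'-\zeta)\,\dd x\,\dd\zeta .
\]
Put $\chi_Q(y)=C_0\,2^{j(D-2)/2}\exp(-m^24^{-j-1}-2^j|y-\xi|)$ with a large constant $C_0$. The ratio $|Q|^{1/2}\ee^{-m^2x/2}g_{x/2}(y-\zeta)/\chi_Q(y)$ is at most $1$ on $Q$, and it is Lipschitz in $(4^jx,2^j\zeta)$, uniformly in $y$ and $Q$. Hence $K_Q\leq\chi_Q\otimes\chi_Q$. Subdividing $Q$ and taking the infimum over each piece, we also get for every $\alpha>0$ a decomposition
\begin{equation}\label{eq:rank}
K_Q=\sum_{i\in\mathcal I_Q}f_i\otimes f_i+K_Q',\qquad f_i\geq0,\qquad0\leq K'_Q\leq\alpha\,\chi_Q\otimes\chi_Q,
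\end{equation}
with $|\mathcal I_Q|$ bounded in terms of $\alpha$. These inequalities are pointwise.

Define $d(Q,Q')=|j-j'|+\log_2(1+2^{\min\{j,j'\}}|\xi-\xi'|)$. At most $C^{r+1}$ boxes $Q'$ have $d(Q,Q')\leq r$. On $(\R^D)^q$, a box is a $q$-tuple of boxes, $K_Q$ and $\chi_Q$ are products, and $d$ is a sum. The facts just listed remain true.

A \emph{labelling} $\bQ$ of a diagram assigns a box to each edge and each leg, and so a box $Q_h$ to each half-edge $h$. Let $d_v$ be the sum of $d(Q_h,Q_{h'})$ over the pairs of half-edges at $v$, and put
\[
d(\bQ)=\sum_vd_v,\qquad W(\bQ)=\prod_v\int\prod_{h\text{ at }v}\chi_{Q_h}(y)\,\dd y .
\]

\begin{lemma}\label{lem:power}
Let $\gamma$ be a connected convergent diagram with $s$ vertices and any number $r\geq1$ of legs. For non-negative functions $z^1,\dots,z^r$ on the boxes,
\[
\sum_{\bQ}2^{c\,d(\bQ)}\,W(\bQ)\prod_{i=1}^rz^i(Q_i)\leq C^s\,\|z^1\|_1\prod_{i=2}^r\|z^i\|_{12/5},
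\]
where $Q_i$ is the box of leg $i$. The constants do not depend on $r$.
\end{lemma}
\begin{proof}
The coefficients of this multilinear form are non-negative and factorize over the $q$ copies. So the case $q=1$ can be applied to one copy at a time, and we assume $q=1$.

Let $o_v$ be the difference between the largest and smallest scale at $v$. For every $y$ we have $d(Q,Q')\leq|j-j'|+2^{j+1}|y-\xi|+2^{j'+1}|y-\xi'|$. For small $c$, we may thus replace $2^{cd_v}$ by $2^{ck^2o_v}$ if we halve the spatial decay rate of every $\chi_Q$. Now fix all scales and sum over the points $\xi$. Put
\[
n_j(\theta)=2^{j((D-2)/2-D\theta)}\exp(-m^24^{-j-1}).
\]
An edge of scale $j$ gives at most $Cn_j(0)^2\exp(-2^j|y-y'|/4)$. As a function of $y-y'$, this has $L^{1/(\theta+\theta')}$ norm at most $Cn_j(\theta)n_j(\theta')$. A leg of scale $j$ gives a function with $L^{1/\theta}$ norm at most $Cn_j(\theta)\|z^i(j,\cdot)\|_{1/\theta}$. Both bounds are uniform over exponents in $[1,\infty]$.

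Join all legs to a new root vertex to form a graph $\gamma^+$. Give each half-edge a weight $\theta_h\geq0$, and each edge the sum of its two weights. Suppose that the total weight is $s$, and that for each non-empty set $A$ of vertices of $\gamma$,
\begin{equation}\label{eq:polytope}
\theta(\text{edges inside }A)\leq|A|-1,\qquad\theta(\text{edges inside }A\text{ and legs at }A)\leq|A| .
\end{equation}
Then the weights are a convex combination $\sum_T\lambda_T1_T$ of spanning trees of $\gamma^+$ \cite{Edm}. For functions $F_e\geq0$ on the edges and legs, write $\prod_eF_e=\prod_T(\prod_{e\in T}F_e^{1/\theta_e})^{\lambda_T}$, after bounding factors of weight zero by their supremum. Integrals over trees factorize, so H\"older's inequality bounds the integral by $\prod_e\|F_e\|_{1/\theta_e}$. It remains to choose the weights.

In case (C), choose two different half-edges at each vertex, one of largest and one of smallest scale. Give them the weights $\frac1k+\frac1{k(k+1)}$ and $\frac1k-\frac1{k(k+1)}$, respectively, and give the others $\frac1k$. The weights lie in $[\frac1{k+1},\frac5{12}]$ and sum to $1$ at each vertex. Every connected subgraph with an edge has $\ext\geq k+1$, which gives \eqref{eq:polytope}. Moreover, $\prod_hn_{j_h}(\theta_h)=\prod_v2^{-Do_v/(k(k+1))}$. For small $c$ and a fixed scale of leg $1$, summing the other scales along a spanning tree costs $C^s$. The last sum produces $\|z^1\|_1$.

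In case (M), start with all weights equal to $\vartheta\leq1/3$. They satisfy \eqref{eq:polytope}, which says that no set of edges of $\gamma^+$ has weight above its rank. Raise the weights of the edges of $\gamma$ and of leg $1$, one after another, as far as this permits. Each of them then lies in a set whose weight equals its rank. By submodularity the union of these sets has the same property. It spans $\gamma^+$, so the total weight is $s$. By \eqref{eq:theta}, $n_j(\theta)\leq C2^{-c'|j|}$ for $\vartheta\leq\theta\leq1$. For small $c$, the sum over all scales again costs $C^s$.
\end{proof}

\subsection{The moment bound with cutoffs}

In this subsection $n\geq1$ is arbitrary, also in case (C). Let $\cQ$ be a finite non-empty set of boxes for $\R^D$. For a connected convergent diagram $G$, let $Z_G^{\cQ}$ be the integral over all positions with $\sum_{Q\in\cQ}K_Q$ on the edges and $\sum_{Q\in\cQ}\chi_Q$ on the legs. For other diagrams put $Z_G^{\cQ}=0$.

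\begin{proposition}\label{prop:core}
For $N\geq2$, we have $\EE[(Z_G^{\cQ})^q]\leq(N|\cQ|)^C\Lambda^{qE}$.
\end{proposition}
\begin{proof}
The $q$-th power is the same integral on $(\R^D)^q$, with boxes in $\cQ^q$. We will choose a large constant $R$ and then a small constant $\alpha$. The symbol $\lesssim$ hides a power of $N|\cQ|$ that may depend on them. The constants $c,C$ in this proof do not.

\smallskip\noindent\emph{Step 1: cutting the diagram into clusters.}
Expand the sum over the boxes of the edges. Let $\cH$ be the set of \emph{heavy} boxes, those used by more than $\alpha N$ edges. As $|\cH|\leq k/\alpha$, there are $\lesssim1$ choices, and we fix one. Let $\cH'$ be the set of boxes within distance $R$ of $\cH$. For $Q\in\cH'$, insert \eqref{eq:rank} and call the indices $i$ \emph{colours}. Their number is bounded. Write
\[
K^\flat=\sum_if_i\otimes f_i,\qquad K^\sharp=K^{\otimes q}-K^\flat\geq0 .
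\]
We also fix the number $n_i$ of half-edges of each colour, again among $\lesssim1$ choices.

Cut each coloured edge into two \emph{cut legs}, and call the components \emph{clusters}. A cluster is convergent, has at most $N$ vertices, has at least one cut or original leg, and uses no box outside $\cH'$ on more than $\alpha N$ edges. We keep these restrictions and drop all others. The cut legs can be rejoined in $\prod_i(n_i-1)!!\lesssim\prod_i(n_i/\ee)^{n_i/2}$ ways. Put
\[
\varphi=\sum_i\Big(\frac{n_i}{kN}\Big)^{1/2}f_i,\qquad\mu=\sum_i\frac{n_i}{kN}\leq1,
\]
and evaluate clusters with $\varphi$ on the cut legs and $K^\sharp/(kN)$ on the edges. On expanding the factors $\varphi$, we see that our sum over diagrams is $\lesssim(kN)^E\ee^{-kN\mu/2}$ times the sum over all collections of clusters on $N$ vertices.

For $\lambda>0$, give a cluster on $s$ labelled vertices the further factor $(\lambda N)^s/s!$. Among clusters without original legs, let $\mathcal L$ be the sum of those with loops. Let $N\mathcal T(\lambda)$ be the sum of the trees, now without restrictions on size or boxes. Let $\mathcal S$ be the sum over collections of at most $n$ clusters that each carry an original leg and together carry all of them. By the exponential formula, the sum over all collections is at most $N!\,(\lambda N)^{-N}\mathcal S\,\ee^{N\mathcal T+\mathcal L}$. As $(kN/\ee)^E\lesssim\mathsf D_{N,n}$, the contribution to the expectation is
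\begin{equation}\label{eq:master}
\lesssim\ \mathcal S\,\ee^{\mathcal L}\exp\Big(N\Big[\tfrac k2(1-\mu)-1-\log\lambda+\mathcal T(\lambda)\Big]\Big).
\end{equation}

\smallskip\noindent\emph{Step 2: summing the clusters.}
Let $\lambda_0=\ee^{k/2}\Lambda^{-qk/2}$. We claim that $R$ and $\alpha$ can be chosen so that, for $\lambda\leq2\lambda_0$, the series $\mathcal T$ converges, $\mathcal L$ is bounded in terms of $R$ and $\alpha$, and $\mathcal S\lesssim1$.

We have $\sum_{i\in\mathcal I_Q}f_i^2\leq\chi_Q^2$. Cauchy--Schwarz therefore gives $\varphi\leq\sum_{Q\in\cH'}z(Q)\chi_Q$, where $z(Q)^2=\sum_{i\in\mathcal I_Q}n_i/(kN)$. Here $\|z\|_2\leq1$, and $z^2\leq\alpha$ outside $\cH$. So the function $\tilde z$ that equals $z$ on $\cH$ and $\alpha^{-1/12}z$ elsewhere has $\|\tilde z\|_{12/5}\leq2$.

Let $M$ denote any factor that is bounded in terms of $R$ and $\alpha$ for clusters without original legs, and is $\lesssim1$ for the others. Apply Lemma~\ref{lem:power} with $\tilde z$ on the cut legs and the indicator of $\cQ^q$ on the original legs. For each cluster diagram with $s$ vertices it gives the bound $MC^s$. For $s\geq2$ we now gain a small factor per vertex. Call a vertex \emph{marked} if it has a cut leg, or an edge with a box in $\cH'$. There are three kinds of labellings.
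\begin{enumerate}
\item[(a)] If $d(\bQ)>Rs/12$, we gain $2^{-cRs/12}$.
\item[(b)] Suppose $d(\bQ)\leq Rs/12$ and at least $s/6$ vertices are marked. Then at least $s/12$ marked vertices have $d_v\leq R$. If such a vertex has a cut leg with a box in $\cH$, then its edges have boxes in $\cH'$. So each of them has an edge with a box in $\cH'$, which gains $\alpha$ by \eqref{eq:rank}, or a cut leg with a box outside $\cH$, which gains $\alpha^{1/12}$. In total we gain $\alpha^{s/144}$.
\item[(c)] Suppose $d(\bQ)\leq Rs/12$ and fewer than $s/6$ vertices are marked. If the cluster has $n'$ original legs, then at least $5s/4-n'/2$ edges have boxes outside $\cH'$. At least $s/4-n'/2+1$ of them lie outside any given spanning tree. We will see that few diagrams admit such a labelling.
\end{enumerate}

To specify a cluster diagram with $s$ vertices and $\ell$ loops, first choose a spanning tree, the original legs, and the other half-edges to be paired. This can be done in $C^ss!$ ways. Then pair these half-edges, in at most $(ks)^\ell$ ways. Multiplying by $(\lambda N)^s(kN)^{-(s-1+\ell)}/s!$ gives at most $(C\lambda)^sN(s/N)^\ell$. For $s\leq N$, the sum over $1\leq\ell\leq ks$ is at most $(C\lambda)^s$.

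For diagrams with a labelling of kind (c), choose the boxes of all half-edges before pairing. Starting at a leg and following the tree, there are at most $MC^{Rs}$ choices, because $d(\bQ)\leq Rs/12$. A half-edge with a box outside $\cH'$ now has at most $2\alpha N$ possible partners. For $\ell\geq1$, the number of pairings is thus at most $ks\,(kN)^{\ell-1}\alpha^{s/4-n/2}$. A tree of kind (c) has an original leg and $s\leq2n$, so it can be absorbed into $M$.

Altogether, the clusters with $s$ vertices and at least one loop contribute at most
\[
M\Big[(C\lambda)^s\big(2^{-cRs/12}+\alpha^{s/144}\big)+(C^R\lambda)^s\alpha^{s/4}\Big],
\]
and the trees contribute at most $N$ times this. The case $s=1$ is absorbed into $M$. Choose $R$, and then $\alpha$, so that the bracket is at most $3\cdot2^{-s}$ for $\lambda=2\lambda_0$. This proves the claim.

\smallskip\noindent\emph{Step 3: the trees.}
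Planted trees are generated by the power series in $\lambda$ defined by
\[
\Psi=\varphi+K^\sharp J,\qquad J=\lambda\Psi^{k-1}.
\]
Trees with a distinguished vertex sum to $\nu:=\lambda\mathcal T'(\lambda)=\lambda\int\Psi^k$. Trees with a distinguished edge sum to $kb/2$, where $b=(J,K^\sharp J)\geq0$. A tree has one more vertex than edges, so $\mathcal T=\nu-kb/2$. The square bracket in \eqref{eq:master} becomes
\begin{equation}\label{eq:rate}
\tfrac k2(1-\mu-b)+\nu-1-\log\lambda .
\end{equation}
If $\nu\leq1$ at $\lambda=\lambda_0$, we take this value of $\lambda$, and \eqref{eq:rate} is at most $\frac{qk}2\log\Lambda$. Otherwise we take $\lambda<\lambda_0$ with $\nu=1$. Then $\|J\|_{k'}=\lambda^{1/k}$. With $a=(J,K^\flat J)$, Cauchy--Schwarz and \eqref{eq:HLS} give
\[
1=(J,\Psi)^2=\big((J,\varphi)+b\big)^2\leq(\sqrt{\mu a}+b)^2\leq(\mu+b)(a+b)\leq(\mu+b)\,\Lambda^q\lambda^{2/k}.
\]
Since $1-x+\log x\leq0$, applied to $x=\mu+b$, the expression \eqref{eq:rate} is again at most $\frac{qk}2\log\Lambda$. Insert this into \eqref{eq:master}.
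\end{proof}

\subsection{Removing the cutoffs}

Call a non-empty set $F$ of edges \emph{dense} if it touches at most $4|F|/5$ vertices. Let $\mathsf b(G)$ be the maximum of $\sum_F\min\{|F|,\log N\}$ over families of disjoint dense sets. We show that the range of scales is controlled by $\mathsf b(G)$, which is rarely large. Throughout, $N$ is large.

\begin{lemma}\label{lem:dense}
For each $\beta>0$ there is a constant $C_\beta$ with $\EE[\ee^{\beta\mathsf b(G)}]\leq N^{C_\beta}$.
\end{lemma}
\begin{proof}
There are at most $(CN/f)^{4f/5}(Cf)^f$ possible dense sets of $f$ pairs of half-edges. Any $j$ disjoint pairs are all edges with probability at most $(C/N)^j$. A disjoint family has at most $k/\eta$ members with more than $\eta N$ edges. Summing over all families of smaller sets gives
\[
\EE[\ee^{\beta\mathsf b(G)}]\leq N^{\beta k/\eta}\exp\Big(\sum_{1\leq f\leq\eta N}\big(C\ee^\beta(f/N)^{1/5}\big)^f\Big).
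\]
The sum is at most $1$ if $\eta$ is small in terms of $\beta$.
\end{proof}

Let $\langle\cdot\rangle$ be the average over $t$ with density $\ee^{-H}/I_G$.

\begin{lemma}\label{lem:range}
Every admissible diagram satisfies $\langle\|t\|_\infty\rangle\leq C(\mathsf b(G)+\log N)$.
\end{lemma}
\begin{proof}
Put $\sigma_\Delta(s)=\sum_e\ee^{-|t_e-s|/\Delta}$. For fixed $t$, draw a spanning tree $T$ with probability proportional to $\prod_{e\notin T}x_e$. Then $\partial\log\U_G/\partial t_e$ is the probability that $e\notin T$. If $|B_s\setminus T|=L(B_s)+r$, we get another spanning tree by adding $r$ edges of $B_s$ and deleting $r$ edges outside $B_s$. The ratio of the old weight to the new one is the product of $\ee^{-|t_e-s|}$ over these $2r$ edges. So a given $r\geq1$ has probability at most $\sigma_1^{2r}/(2r)!\leq(\ee\sigma_1/2r)^{2r}$. Splitting at $r=\ee\sigma_1$ shows that the mean of $r$ is at most $4\sigma_1$. Hence
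\[
\Phi(s):=-\sum_{e\in B_s}\frac{\partial H}{\partial t_e}\geq\omega(B_s)-(2D+1)\sigma_1(s),
\]
for all $s$ in case (C) and for $s<0$ in case (M).

Take a function $w(s)\geq0$, which may depend on $t$ and vanishes for $s>0$ in case (M). The vector field $V_e=\int_0^{t_e}w(s)\,\dd s$ has $V\cdot\nabla H=\int w\Phi\,\dd s$. In case (C) this uses $\sum_e\partial H/\partial t_e=0$, and $V_{e_0}=0$. Integration by parts gives
\begin{equation}\label{eq:ibp}
\langle Y\rangle\leq\Big\langle\operatorname{div}V+(2D+1)\int w\sigma_1\,\dd s\Big\rangle,\qquad\text{where }Y=\int w(s)\,\omega(B_s)\,\dd s .
\end{equation}
Our choices of $w$ contain a constant $\Delta\geq4$, and \eqref{eq:coercive} justifies the integration by parts for them. Until $\Delta$ is fixed, $c$ and $C$ are independent of it.

\smallskip\noindent\emph{Case (M).}
Take $w(s)=\ee^{-s/\Delta}$ for $s<0$, and let $X=\sum_e\exp(t_e^-/\Delta)$. Then $\operatorname{div}V\leq X$ and $\int w\sigma_1\leq4X$, while $Y\geq c\Delta(X-E)$ by \eqref{eq:theta}. For large $\Delta$, \eqref{eq:ibp} gives $\langle X\rangle\leq2E$. By scaling, $\langle\sum_ex_e\rangle=\omega(E_G)\leq E$. Jensen's inequality now gives $\langle\|t\|_\infty\rangle\leq C\log N$.

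\smallskip\noindent\emph{Case (C).}
Take $w=(1+\sigma_\Delta/\log N)^{-1}$, and let $w_e=w(t_e)$ and $X=\sum_ew_e$. The function $\log w$ is $1/\Delta$-Lipschitz in $s$, so $w(s)\leq\min\{1,w_e\ee^{|s-t_e|/\Delta}\}$. Also $|\partial w/\partial t_e|\leq w^2\ee^{-|s-t_e|/\Delta}/\Delta$. Integrating these bounds gives
\begin{equation}\label{eq:w}
\operatorname{div}V\leq3X,\qquad\int w\sigma_1\leq4X,\qquad\int w\sigma_\Delta\leq2\Delta\sum_ew_e\log\frac{\ee}{w_e}\leq C\Delta X\log N .
\end{equation}
In particular $\langle Y\rangle\leq C\langle X\rangle$. We claim that, for every $t$,
\begin{equation}\label{eq:X}
X\leq3\ee\,\mathsf b(G)+CY/\Delta .
\end{equation}

Let $\operatorname{cut}(s)$ count the vertices that meet both $B_s$ and its complement. By \eqref{eq:omega} and primitivity, $\operatorname{cut}(s)\leq C\omega(B_s)$. Divide $\R$ into windows $W_i=(i\Delta,(i+1)\Delta]$. Consider a window that contains $a_i>0$ of the $t_e$. Choose $s^\pm\in W_{i\pm1}$ that minimize $\operatorname{cut}$, and put
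\[
c_i=\operatorname{cut}(s^-)+\operatorname{cut}(s^+),\qquad F_i=B_{s^+}\setminus B_{s^-} .
\]
Then $|F_i|\geq a_i$. Apart from at most $c_i+k$ exceptions, a vertex touched by $F_i$ has all its half-edges in $F_i$. So $F_i$ touches at most $\frac23|F_i|+c_i+k$ vertices, and it is dense if $c_i+k\leq a_i/10$. It is also dense if $c_i=0$, since then $F_i=E_G$.

If $F_i$ is dense, the window contributes at most $\ee\min\{a_i,\log N\}$ to $X$, because $\sigma_\Delta\geq a_i/\ee$ on it. The sets $F_i$ with $i$ in one class modulo $3$ are disjoint. This gives the first term of \eqref{eq:X}. If $F_i$ is not dense, then
\[
a_i\leq10(k+1)c_i\leq\frac C\Delta\int_{W_{i-1}\cup W_{i+1}}\omega(B_s)\,\dd s .
\]
As $w$ varies by a bounded factor over three windows, this gives the second term.

For large $\Delta$, we conclude that $\langle X\rangle$ and $\langle Y\rangle$ are at most $C\mathsf b(G)$. Finally, integrate the identity $1=w+w\sigma_\Delta/\log N$ from $\min_et_e$ to $\max_et_e$, where $\omega(B_s)\geq\frac12$. By \eqref{eq:w}, $\|t\|_\infty\leq2Y+C\Delta X$.
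\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}(ii)]
We may assume that $N$ is large. We write $I_G$ as an integral over the positions of all vertices of a connected convergent diagram $G'$. In case (M), take $G'=G$ and put $g_1$ on the first leg. In case (C), cut the lexicographically first edge $e_0$ and put $g_{1/2}$ on both new legs. The other legs carry the function $1$. The map $G\mapsto G'$ is injective, and $\mathsf D_{N,n+2}=2E\,\mathsf D_{N,n}$.

Let $\tau=\tau(G)=\lceil C(\mathsf b(G)+\log N)\rceil$ with $C$ large. By Lemma~\ref{lem:range}, the region $\|t\|_\infty\leq\tau$ carries at least half of $I_G$. Given $t$, the vertices and edge midpoints are centred Gaussian vectors. Their variances are at most $C(1+\sum_ex_e)$, since an effective resistance is at most the length of a path. So with probability at least $1/2$ they all lie in the ball of radius $N^2\ee^\tau$.

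Let $\cQ_\tau$ be the set of boxes that meet $\{|\log x|\leq\tau,\ |\zeta|\leq N^2\ee^\tau\}$. Then $N|\cQ_\tau|\leq\ee^{C\tau}$. On the ball, each leg function is at most $C\sum_{Q\in\cQ_\tau}\chi_Q$. Therefore $I_G\leq CZ_{G'}^{\cQ_\tau}$. Cauchy--Schwarz and Proposition~\ref{prop:core} for the moment $2q$ give
\[
\EE[I_G^{\,q}]\leq\sum_{\tau\geq\log N}\mathbb P\big(\tau(G)=\tau\big)^{1/2}\,\ee^{C\tau}\Lambda^{qE}.
\]
By Lemma~\ref{lem:dense} with a large $\beta$, the sum is at most $N^C\Lambda^{qE}$.
\end{proof}

\section{Global sampling}\label{sec:algo}

Real numbers are rounded to polynomially many digits, and total variation distances refer to the rounded variables.

\subsection{Individual Feynman integrals}

We use the following result \cite{DFK,KLS}. Let a convex body in $\R^d$ be given by a weak membership oracle, an inner ball and an outer ball. One can estimate its volume within a factor $1\pm\varepsilon$, with failure probability $\varepsilon$, and sample from it within total variation distance $\varepsilon$ of the uniform law. The runtime is polynomial in $d$, $1/\varepsilon$ and the description of the balls.

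\begin{proposition}\label{prop:single}
For an admissible diagram, one can estimate $I_G$ and sample from $\ee^{-H}/I_G$, with the same guarantees, in time polynomial in $E$ and $1/\varepsilon$.
\end{proposition}
\begin{proof}
Let $d\leq E$ be the number of variables. On $[-1,0]^d$ we have $H\leq CE$, so $I_G\geq\ee^{-CE}$. Let $\mathcal B=[-R,R]^d$ in case (C) and $\mathcal B=[-R,\log R]^d$ in case (M). By \eqref{eq:coercive}, $H\geq R/2$ outside $\mathcal B$. The integral over the outside is thus at most $\ee^{-R/4}\int\ee^{-\|t\|_\infty/4}\dd t=\ee^{-R/4}8^dd!$. This is below $\varepsilon I_G$ for a polynomially large $R$.

On $\mathcal B$ we have $0\leq H\leq M$ for a polynomially large $M\geq1$. Following \cite{DF}, take $r=\lceil2M^2/\varepsilon\rceil$ and consider
\[
\big\{(t,w)\in\mathcal B\times\R^r:\ 0\leq w_i\leq1-H(t)/r\text{ for all }i\big\}.
\]
This set is convex and lies between $\mathcal B\times[0,\frac12]^r$ and $\mathcal B\times[0,1]^r$. Membership can be tested in polynomial time, because $\U_G$ is a determinant. The fibre over $t$ has volume $(1-H/r)^r=\ee^{-H}(1+O(\varepsilon))$. Apply the quoted result and rescale $\varepsilon$.
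\end{proof}

\subsection{Polynomial-time evaluation of perturbative coefficients}

\begin{lemma}\label{lem:first}
Admissible diagrams exist for all large $N$ with $kN-n$ even. Whenever they exist, $\EE[I_G(p)]\geq c\,(N(1+P))^{-C}\Lambda^E$.
\end{lemma}
\begin{proof}
The existence statement and case (C) follow from Lemma~\ref{lem:random} and Theorem~\ref{thm:moments}(i).

In case (M), let $G$ be admissible, and suppose that a subtree $T$ with $w$ vertices carries all legs and all self-loops. Routing the momenta through $T$ gives $\mathcal R_G\leq P^2\sum_{e\in T}x_e$. Let $h=1/(1+P)$ and restrict $x_e$ to $[h^2,2h^2]$ on $T$. In \eqref{eq:pos}, put one vertex of $T$ at the origin and the others in the ball of radius $h$. Each edge of $T$, together with one vertex, contributes at least $ch^2$. Other edges between vertices of $T$ contribute at least $c$. Edges that leave $T$ contribute at least $c\psi$, by \eqref{eq:psi}. Lemma~\ref{lem:bethe} gives
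\[
I_G(p)\geq(ch^2)^w\Lambda^E .
\]

For bounded $N$, take $T$ spanning. For large $N$, take a path of $n$ vertices with one leg each. Join its other $n'=(k-3)n+2$ half-edges to the legs of a diagram on $N-n$ vertices, as provided by Lemma~\ref{lem:random} with $g=2D$. The result is 1PI and has no cycle of length at most $2D$, so it is admissible. This produces $c\,\mathsf D_{N-n,n'}\geq N^{-C}\mathsf D_{N,n}$ diagrams with $w=n$.
\end{proof}

The following algorithm contains a sufficiently large constant $C_*=C_*(k,D,n)$.

\begin{algorithm}[Sampling the Feynman measure]\label{algo}\mbox{}

\textbf{Input:} The loop order $L$, an accuracy $\varepsilon$, and in case (M) rational Euclidean momenta.

\textbf{Output:} An estimate of $\Gamma_{L,n}(p)$ and a metric graph $(G,x)$.

\smallskip
Repeat the following steps $S=\lceil(2N(1+P))^{C_*}\varepsilon^{-3}\rceil$ times.
\begin{enumerate}
\item Draw a uniformly random diagram $G$. If it is inadmissible, record the weight $0$ and skip the other steps.
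\item Use Proposition~\ref{prop:single}, with accuracy $\varepsilon/S$, to get an estimate $\hat I$ of $I_G$ and a sample $x=\ee^t$.
\item Record $(G,x)$ with the weight $\hat I\exp(-\mathcal R_G(x))$.
\end{enumerate}
Return the mean weight times $\mathsf D_{N,n}/(N!\,k!^N)$. If some weight is positive, also return one recorded pair, chosen with probability proportional to its weight.
\end{algorithm}

By the \emph{Feynman measure} we mean the probability measure on pairs $([G],x)$ that is proportional to the integrand of \eqref{eq:I} divided by $|\mathrm{Aut}(G)|$. Reading $x$ projectively turns it into a measure on the moduli space of graphs used in \cite{Bor25}.

\begin{theorem}\label{thm:main}
Fix $k,D,n$ as in case (M) or (C). A randomized algorithm computes $\Gamma_{L,n}(p)$ within a factor $1\pm\varepsilon$, with probability at least $1-\delta$, in time polynomial in $L$, $P$, $1/\varepsilon$, $\log(1/\delta)$ and the length of the input. If $\Gamma_{L,n}(p)>0$, it also samples from the Feynman measure within total variation distance $\varepsilon$.
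\end{theorem}
\begin{proof}
Admissibility can be tested in polynomial time: $\omega$ is submodular, so it can be minimized over the sets that contain one given edge and, in case (C), avoid another \cite{GLS}. Computing $\mathcal R_G$ requires only linear algebra. Hence Algorithm~\ref{algo} runs in polynomial time.

Suppose first that Step~2 is exact. The weights are then independent copies of a variable $w$ with mean $\bar w=\EE[I_G(p)]$, and $0\leq w\leq I_G$. If $\bar w=0$, the output is correct. Otherwise, by Theorem~\ref{thm:moments}(ii) and Lemma~\ref{lem:first}, the second moment of $w$ is at most $(2N(1+P))^{C_*}\bar w^2$. Let $A$ be any measurable set of pairs. By Chebyshev's inequality, the empirical mean of $w1_A$ is within $\varepsilon\bar w$ of its expectation with probability at least $1-\varepsilon$. Taking $A$ to be everything proves the accuracy of the estimate. Taking ratios shows that the returned pair lies in $A$ with the correct probability, up to $O(\varepsilon)$.

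The errors in Step~2 change the weights by factors $1\pm\varepsilon$, except on an event of probability $O(\varepsilon)$. Rescale $\varepsilon$, and take the median of $O(\log(1/\delta))$ independent estimates.
\end{proof}

\subsection{The dependence on the multiplicity}

The restriction to fixed $n$ in Theorem~\ref{thm:main} cannot be removed.

\begin{theorem}\label{thm:hard}
Let $k=3$ and $1\leq D\leq5$. It is NP-hard to approximate $\Gamma_{1,n}(p)$ within a factor $2^n$, even for collinear integer momenta with $P\leq n^{O(1)}$. So a runtime that is also polynomial in $n$ is impossible unless $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}
\begin{proof}
In this proof constants do not depend on $n$, which we may take to be large. In momentum space,
\[
\Gamma_{1,n}(p)=\frac1{2n}\sum_{\sigma\in S_n}\int\frac{\dd^Dl}{\pi^{D/2}}\prod_{i=1}^n\frac1{1+|l+p_{\sigma(1)}+\dots+p_{\sigma(i)}|^2}.
\]
Take $p_i=(Ma_i,0,\dots,0)$, with $M\geq2$ and integers $|a_i|\leq n^C$ of sum zero. Let $r$ be the largest number of parts in a partition of the $a_i$ into zero-sum parts. It is also the largest multiplicity of a partial sum in any ordering. We have
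\begin{equation}\label{eq:gap}
n^{-Cn}M^{-2(n-r)}\leq\Gamma_{1,n}(p)\leq n^{Cn}M^{-2(n-r-D)}.
\end{equation}
For the lower bound, list the parts consecutively and integrate over $|l|\leq1$. For the upper bound, note that for each $l$ at least $n-r$ factors are at most $4/M^2$. Reserve the first $D$ factors, whose product has a bounded integral by H\"older's inequality.

Petrank \cite{Pet} proved that the following problem is NP-hard for some constants $B$ and $\gamma>0$. We are given sets $X_1,X_2,X_3$ of size $\nu$ and a set of triples in $X_1\times X_2\times X_3$, with each element in at least one and at most $B$ triples. We must distinguish the existence of $\nu$ disjoint triples from the case in which there are at most $(1-\gamma)\nu$.

Number each $X_i$ from $1$ to $\nu$. For $x\in X_i$, let $v_x\in\Z^7$ have $(1,x)$ in its $i$-th pair of coordinates and zeros elsewhere. Create an item $-v_x-v_y-v_z$ for each triple $(x,y,z)$, and one item $v_x$ for each occurrence of $x$ in a triple. \emph{Tag} exactly one copy of each $v_x$, by setting its last coordinate to $1$, $1$ or $-2$ for $i=1,2,3$. The items sum to zero, and their number $n\leq4B\nu$ is four times the number of triples. Reading the vectors in base $n^3$ gives integers $a_i$ with the same zero-sum subsets.

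Every zero-sum part has size divisible by four. A part of size four consists of a triple and its elements, either all tagged or all untagged. So $\nu$ disjoint triples give $r=n/4$. Conversely, if $r=n/4-j$, then at most $8j$ items lie in larger parts, and the tagged parts of size four give at least $\nu-8j$ disjoint triples. In the second case of the problem, therefore, $r\leq n/4-cn$. With $M$ a large fixed power of $n$, the bounds \eqref{eq:gap} for the two cases differ by more than a factor $4^n$.
\end{proof}

\section{Some applications}\label{sec:app}

\subsection{Massive \texorpdfstring{$\phi^3$}{phi3} theory in three dimensions}

For $k=D=3$ and $n\geq2$, Theorem~\ref{thm:main} computes the complete 1PI coefficient. For fixed momenta, \eqref{eq:Gamma}, Theorem~\ref{thm:moments} and Lemma~\ref{lem:first} also give
\[
\Gamma_{L,n}(p)=L!\,\big(\tfrac32\Lambda^3\big)^L\,L^{O(1)} .
\]
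This proves the instanton growth rate that was measured in \cite{MW}. At zero momentum, inserting a leg into an edge differentiates with respect to the squared mass. As in \cite{MW}, this gives $\Gamma_{L,n+1}(0)=(\frac32L+n-3)\,\Gamma_{L,n}(0)$. So at zero momentum the cost is polynomial in $n$ as well.

\subsection{The primitive \texorpdfstring{$\phi^4$}{phi4} beta function}

For $k=D=4$, the sharp Sobolev inequality \cite{Tal} reads $\int|\nabla f|^2\geq2(8\pi^2/3)^{1/2}\|f\|_4^2$, so $\Lambda^2=3/2$. Moreover $E=2L$, and the prefactor in \eqref{eq:Gamma} is $L!\,(2/3)^LL^{O(1)}$. Primitive graphs have no self-loops.

\begin{corollary}
Every primitive $L$-loop $\phi^4$ graph has period at least $c\,(3/2)^L$. For large $L$,
\[
L^{-C}\,L!\leq\beta^{\mathrm{prim}}_{L+1}\leq L^{C}\,L! .
\]
The coefficient $\beta^{\mathrm{prim}}_{L+1}$ can be computed within a factor $1\pm\varepsilon$ in randomized time polynomial in $L$ and $1/\varepsilon$.
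\end{corollary}

\section{Perspectives \& generalizations}\label{sec:persp}

\begin{itemize}
\item We do not know whether $\EE[I_G^2]/\EE[I_G]^2$ stays bounded. Its true growth determines how many graphs Algorithm~\ref{algo} needs in practice.
\item Proposition~\ref{prop:core} relies on position space. Non-integer dimensions would require a version in Schwinger parameters alone.
\item Counterterms and Minkowskian kinematics destroy the positivity that we use throughout. The complexity of fully renormalized coefficients remains open.
\item The hard instances of Theorem~\ref{thm:hard} have momenta much larger than the mass. A polynomial dependence on the multiplicity may still be possible when each momentum is bounded.
\end{itemize}

\end{document}
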